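\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage[british]{babel}
\usepackage{enumerate}
\usepackage[margin=28mm]{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\cC{\mathcal{C}}
\newcommand\cO{\mathcal{O}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fS{\mathfrak{S}}
\newcommand\eps{\varepsilon}
\newcommand\vol{\operatorname{vol}}
\newcommand\lcm{\operatorname{lcm}}
\newcommand\Nm{\operatorname{Nm}}
\newcommand\Rg{R_{\mathrm{gen}}}
\newcommand{\Mod}[1]{\;(\mathrm{mod}\,#1)}

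\begin{document}

\title[Linear correlations of $R_f$ without nilsequences]
{Linear correlations of representation functions of binary quadratic
forms without nilsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R_f(n)$ count the representations of $n$ by a primitive positive
definite binary quadratic form $f$. We give a short proof of
Matthiesen's asymptotic for
$$\sum_{n \in K \cap \Z^d} R_{f_1}(\psi_1(n)) \cdots R_{f_t}(\psi_t(n)),$$
valid for every convex body $K$ and every system of affine linear forms
of finite complexity, and we obtain a power saving in the error term.

The proof uses no inverse theorem for the Gowers norms, no nilsequences,
no pseudorandom majorant and no $W$-trick. Its main step shortens a
divisor sum by moving a small prime factor from a divisor to the
complementary divisor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
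\tableofcontents

\section{Introduction}

The number of ways of writing $n$ as a sum of two squares is
$4\sum_{a \mid n} \chi_{-4}(a)$. In order to find the mean value of this
function one pairs $a$ with $n/a$, so that only divisors
$a \leq \sqrt n$ remain, and then counts multiples of $a$. It is tempting
to treat a product of $t$ such functions, evaluated along linear forms in
$d$ variables of size $N$, in the same way. This leads to counting points
of lattices of index up to $N^{t/2}$ in a region of volume about $N^d$,
and the approach breaks down when $t$ is large compared with $d$.

Matthiesen \cite{M12} obtained an asymptotic for all $t$, and for
arbitrary positive definite binary quadratic forms, by means of the
nilpotent Hardy--Littlewood method of Green and Tao \cite{GT}. We shall
show that the naive approach can be rescued. Inside a linear correlation,
the divisors exceeding a small power of $N$ make a negligible
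contribution, and this follows from little more than the Cauchy--Schwarz
inequality.

\subsection*{Notation}
For real $N \geq 1$ we put $[N] = \Z \cap [1,N]$. We write
$e(x)=\exp(2\pi i x)$, denote averages by $\E$ and the $p$-adic valuation
by $v_p$, and give $\Z_p$ its Haar probability measure. The notation
$u \mid q^\infty$ means that $u$ is a positive integer all of whose prime
factors divide $q$. For a positive definite integral binary quadratic
form $f$ let
\begin{align*}
R_f(n) &= |\{z \in \Z^2 : f(z)=n\}|, \\
\rho_{f,n}(m) &= |\{z \in (\Z/m\Z)^2 : f(z) \equiv n \Mod{m}\}|.
\end{align*}
A system $\Psi=(\psi_1,\dots,\psi_t):\Z^d \to \Z^t$ of non-constant
affine linear forms has \emph{finite complexity} if no two of the forms
are affinely dependent, that is, if no two components of the linear part
$\dot\Psi$ are proportional. Implied constants may depend on $d$, $t$,
$\dot\Psi$, the discriminants of the quadratic forms and an arbitrarily
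small $\eps>0$. They never depend on $\Psi(0)$ or on the convex body. We
assume throughout that $N$ is large.

\subsection*{Methods}
The proof in \cite{M12} constructs a pseudorandom majorant for a
$W$-tricked version of $R_f$ and verifies the linear forms and
correlation conditions for it. It then applies a transferred form of the
Green--Tao--Ziegler inverse theorem \cite{GTZ}, and rules out correlation
with nilsequences by extending the equidistribution theory of
\cite{GTorbits}. None of these steps occurs below.

We test $R_f$ directly against the sequence $g$ that results from fixing
the value of one linear form and averaging the other factors. Only one
substantial property of such sequences is needed: for most small primes
$p$, the mean of $g$ on a prescribed residue class modulo $p$ is close to
its overall mean (Proposition \ref{prop:residues}). Every dilate of $g$
has this property too. Applying it first in $a$ and then in $b$, we find,
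schematically, that
\begin{equation}\label{eq:idea}
\sum_{a \sim A} \sum_{b \sim B} g(ab)
\approx p \sum_{a \sim A/p} \sum_{b \sim B} g(apb)
\approx \sum_{a \sim A/p} \sum_{b \sim pB} g(ab).
\end{equation}
As $p$ may be a small power of $N$, a bounded number of these moves makes
the divisor $a$ small enough for lattice point counting. The same
property allows us to replace $R_f$ by its average over the genus of $f$,
which is a divisor sum. Every step saves a power of $N$, so the classical
bound $R_f(n) \ll n^\eps$ can take the place of a majorant. Apart from
textbook facts, we quote only the three classical results on binary forms
that are stated in Theorem \ref{thm:classical}.

Several ingredients are borrowed. Lemma \ref{lem:pet} is a version of a
lemma of Frantzikinakis, Host and Kra \cite[Lemma 3.5]{FHK}, proved by
Bergelson's PET induction \cite{Bergelson}. Comparing $p1_{p \mid n}$
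with $1$ on average over $p$ is the idea of the Tur\'an--Kubilius
inequality, and is central to the work of K\'atai \cite{Katai} and Tao
\cite{Tao}; see Walsh \cite{Walsh} for a recent application of this
circle of ideas to divisor functions. The sublattices in Proposition
\ref{prop:genus} come from Kneser's method of neighbours \cite{Kneser}.
Matom\"aki, Shao, Tao and Ter\"av\"ainen \cite{MSTT} approximate the
divisor functions in the Gowers norms by short divisor sums, using
nilsequences. What appears to be new is the move \eqref{eq:idea},
together with its analogue for neighbours, as a substitute for the
inverse theorem.

\subsection*{Results}
With the error term $o(N^d)$, the following is \cite[Theorem 1.1]{M12}.

\begin{theorem}\label{thm:main}
For each $t \geq 1$ there is $\delta=\delta(t)>0$ with the following
property. Let $f_1,\dots,f_t$ be primitive positive definite binary
quadratic forms, of discriminants $D_1,\dots,D_t$, and let
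$\Psi:\Z^d \to \Z^t$ have finite complexity. Then for every convex body
$K \subseteq [-N,N]^d$ with $\Psi(K) \subseteq [0,N]^t$ we have
$$
\sum_{n \in K \cap \Z^d} \prod_{i=1}^t R_{f_i}(\psi_i(n))
= \beta_\infty \prod_p \beta_p + O(N^{d-\delta}),
$$
where
$$
\beta_\infty = \vol(K) \prod_{i=1}^t \frac{2\pi}{\sqrt{-D_i}},
\qquad
\beta_p = \lim_{m \to \infty} \E_{a \in (\Z/p^m\Z)^d}
\prod_{i=1}^t \frac{\rho_{f_i,\psi_i(a)}(p^m)}{p^m}.
$$
\end{theorem}

For sums of two squares along four linear forms in two variables,
Heath-Brown \cite{HB} and de la Bret\`eche and Browning \cite{BB} had
proved asymptotics that save a power of $\log N$. Browning and Munshi
\cite{BMu} treat certain such systems by the circle method. Matthiesen's
theorem has since been extended to indefinite forms \cite{M13} and to
norm forms \cite{BM}, and has an analogue for a large class of
multiplicative functions \cite{M20}. These three papers again rely on the
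inverse theorem. Even the quasipolynomial form of that theorem due to
Leng, Sah and Sawhney \cite{LSS} loses too much to give a power saving,
and we know of no earlier power saving for general $\Psi$. Our exponent
$\delta(t)$ is explicit but extremely small.

\section{A reduction to correlation sequences}\label{sec:reduction}

In this section we introduce a seminorm that controls linear
correlations, and reduce Theorem \ref{thm:main} to an approximation
problem for it.

\begin{definition}[Correlation sequences]
Let $\cC$ be the set of all sequences of the form
$$
g(n) = \E_{x \in G} \prod_{i=0}^t F_i(x+nv_i) \qquad (n \in \Z),
$$
where $G$ is any finite abelian group, $v_0,\dots,v_t \in G$, and the
functions $F_i:G \to \C$ are bounded by $1$. For $w:[N] \to \C$ put
$$
\|w\|_N = \sup_{g \in \cC}\ \sup_{I}
\Big| \sum_{n \in I} w(n) g(n) \Big|,
$$
where $I$ runs over the subintervals of $[1,N]$.
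\end{definition}

Clearly $\|w\|_N \leq \sum_{n \leq N}|w(n)|$. If $g \in \cC$ and
$b \in \Z$, then the dilate $n \mapsto g(bn)$ lies in $\cC$. So does
$n \mapsto e(rn/m)g(n)$ for integers $r$ and $m \geq 1$: pass to the
group $G \times \Z/m\Z$ and absorb the two factors of
$e(-ry/m)\,e(r(y+n)/m)$ into $F_0$ and $F_1$. Consequently, if $\phi$ has
period $m$, then $\phi g$ is a linear combination of $m$ members of $\cC$
with coefficients bounded by $\|\phi\|_\infty$. In particular,
\begin{equation}\label{eq:twist}
\|\phi w\|_N \leq m \|\phi\|_\infty \|w\|_N .
\end{equation}

If $K \subseteq [-N,N]^d$ is convex, then only $O((N/m)^{d-1})$ cubes of
a grid of mesh $m \leq N$ meet its boundary; cf.\ \cite[App.~A]{GT}.
Hence a function $H:\Z^d \to \C$ that is periodic modulo $m$, with mean
$\E H$, satisfies the volume packing estimate
\begin{equation}\label{eq:packing}
\sum_{n \in K \cap \Z^d} H(n)
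= \vol(K)\, \E H + O\big(m N^{d-1} \|H\|_\infty\big).
\end{equation}
For $m>N$ this holds trivially.

\begin{lemma}[Control of linear correlations]\label{lem:control}
Let $\Psi$ have finite complexity, let $K \subseteq [-N,N]^d$ be convex
with $\Psi(K) \subseteq [1,N]^t$, and let $w_1,\dots,w_t:[N] \to \C$ be
bounded by $1$. Then
$$
\sum_{n \in K \cap \Z^d} \prod_{i=1}^t w_i(\psi_i(n))
\ll N^{d-1/2} \min_i \|w_i\|_N^{1/2} + N^{d-1}.
$$
\end{lemma}

\begin{proof}
Suppose that the minimum is attained at $i=1$. After a unimodular change
of variables, $K$ lies in $[-CN,CN]^d$ for some $C=O(1)$, and
$$
\psi_i(m,x) = a_i m + b_i + \ell_i(x)
\qquad (m \in \Z,\ x \in \Z^{d-1}),
$$
with $a_1 \geq 1$ and $\ell_1=0$. By finite complexity the linear forms
$\ell_2,\dots,\ell_t$ are non-zero. Tile $\Z^d$ by cubes of integer side
$M \leq N$ and keep those contained in $K$. This loses $O(MN^{d-1})$
points of $K$. Grouped by their first coordinate, the remaining cubes
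form $O(N/M)$ sets $I \times S$, where $I$ is an interval and
$S \subseteq \Z^{d-1}$.

Choose a prime $N' \ll N$ larger than $N$, $2CN$ and the absolute values
of the coefficients of $\dot\Psi$. Regard $S$ as a subset of
$G=(\Z/N'\Z)^{d-1}$, and extend each $w_i$ by zero to $\Z/N'\Z$. For
$i \geq 2$ pick $v_i \in G$ with $a_1\ell_i(v_i) \equiv a_i \Mod{N'}$.
Writing $y=a_1m+b_1$, we have
$\psi_i(m,x) \equiv \ell_i(x+yv_i)+b_i' \Mod{N'}$ for a constant $b_i'$.
The sum over $I \times S$ is therefore
$$
|G| \sum_{y \in a_1I+b_1} w_1(y) g(y), \quad \text{where} \quad
g(y) = \E_{x \in G} 1_S(x) \prod_{i=2}^t w_i(\ell_i(x+yv_i)+b_i').
$$
Here $g \in \cC$, so \eqref{eq:twist}, applied to the indicator function
of $b_1 \Mod{a_1}$, bounds this by $O(N^{d-1}\|w_1\|_N)$. In total we
obtain $O(MN^{d-1}+N^d\|w_1\|_N/M)$, and it remains to take
$M=\max(1,\lfloor (N\|w_1\|_N)^{1/2} \rfloor)$.
\end{proof}

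The rest of the paper establishes the following statement.

\begin{proposition}[Approximation]\label{prop:approx}
The limits $\beta_p$ exist, and their product converges and is $O(1)$.
Moreover, there are $c=c(t) \in (0,1)$ and functions
$R_i^\sharp:[N] \to \R$, bounded by $O(N^\eps)$, such that
\begin{enumerate}[\upshape(a)]
\item for every convex $K \subseteq [-N,N]^d$ with
$\Psi(K) \subseteq [1,N]^t$,
$$
\sum_{n \in K \cap \Z^d} \prod_{i=1}^t R_i^\sharp(\psi_i(n))
= \beta_\infty \prod_p \beta_p + O(N^{d-c});
$$
\item $\|R_{f_i}-R_i^\sharp\|_N \ll N^{1-c}$ for each $i$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition
\ref{prop:approx}]
Recall that $R_{f_i}(n) \ll N^\eps$ for $n \leq N$; this also follows
from Lemma \ref{lem:genus} below. Intersecting $K$ with the half-spaces
$\psi_i \geq 1$ removes $O(N^{d-1})$ lattice points and $O(N^{d-1})$ of
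the volume, so we may assume that $\Psi(K) \subseteq [1,N]^t$. Now
replace the functions $R_{f_i}$ by $R_i^\sharp$ one at a time. By (b) and
Lemma \ref{lem:control}, applied to suitably rescaled functions, each
replacement changes the sum by $O(N^{d-c/2+\eps})$. Part (a) then gives
the theorem with $\delta=c/3$.
\end{proof}

\section{Correlation sequences in residue classes}

Our goal here is to show that members of $\cC$, and their compositions
with quadratic polynomials, are well distributed modulo most small
primes. For $M \geq 1$ and $w:\Z \to \C$ supported in $[-M,M]$, write
$\Delta_h w(n) = w(n)\overline{w(n+h)}$ and
$$
U_s(w) = M^{-s-1} \sum_{n,h_1,\dots,h_s \in \Z}
\Delta_{h_1} \cdots \Delta_{h_s} w(n).
$$
Up to normalisation, this is the $2^s$-th power of a Gowers norm. We need
only the identities $U_1(w)=|M^{-1}\sum_n w(n)|^2$ and
$U_{s+1}(w)=M^{-1}\sum_h U_s(\Delta_h w)$.

\begin{lemma}\label{lem:pet}
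There is $s=s(t) \geq 1$ such that, for all $g \in \cC$, all
$P \in \Z[X]$ of degree at most $2$ and all $w$ supported in $[-M,M]$,
$$
\Big| \frac1M \sum_n w(n) g(P(n)) \Big|^{2^s} \ll U_s(w).
$$
The implied constant depends on $t$ alone.
\end{lemma}

\begin{proof}
Say that a sequence has \emph{type} $(m_1,\dots,m_r)$ if it can be
written as
$$
\gamma(n) = \E_{x \in G} \prod_{i=1}^r \prod_{j=1}^{m_i}
F_{ij}(x+n^2a_i+nb_{ij})
$$
with $|F_{ij}| \leq 1$ and arbitrary, not necessarily distinct,
$a_i,b_{ij} \in G$. Thus $g \circ P$ has type $(1,\dots,1)$ with $r=t+1$.
Define the \emph{successor} of a type to be
$(2m_1,\dots,2m_{r-1},m_r-1)$, where the last entry is deleted if it
vanishes. The length drops after $m_r$ steps, so every type becomes empty
after a finite number $s$ of steps. We prove the inequality, with
$\gamma$ in place of $g \circ P$, by induction on this number.

If $s=1$, the type is $(1)$ and $\gamma$ is a constant of modulus at most
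$1$, so the claim is clear. Let $s>1$. Translating $x$, we may assume
that $a_r=b_{r,m_r}=0$. Then $\gamma(n)=\E_x F_{r,m_r}(x)\Phi(x,n)$,
where $\Phi$ is the product of the other factors. The Cauchy--Schwarz
inequality in $x$ gives
$$
\Big| \frac1M \sum_n w(n)\gamma(n) \Big|^2
\leq \frac1M \sum_{|h| \leq 2M}
\Big| \frac1M \sum_n \Delta_h w(n) \gamma_h(n) \Big|,
$$
where $\gamma_h(n) = \E_x \Phi(x,n)\overline{\Phi(x,n+h)}$. For fixed
$h$, each factor of $\Phi$ with $i<r$ gives two factors of $\gamma_h$
with leading coefficient $a_i$. Each factor with $i=r$ gives two
functions of $x+nb_{rj}$, which we combine into one. Hence $\gamma_h$ has
the successor type. Raise both sides to the power $2^{s-1}$ and apply
H\"older's inequality and the inductive hypothesis. The right hand side
becomes $O(M^{-1}\sum_h U_{s-1}(\Delta_h w)) = O(U_s(w))$.
\end{proof}

We fix this value of $s$ and put
$$\theta = 2^{-s}/3.$$

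\begin{proposition}[Distribution modulo small primes]
\label{prop:residues}
Let $g \in \cC$, let $P \in \Z[X]$ have degree at most $2$, and let
$1 \leq Q \leq M^\theta$. For each prime $p \leq Q$ let $r_p$ be an
integer and $I_p \subseteq [-M,M]$ a possibly empty interval. Then
$$
\sum_{p \leq Q} \Big| \sum_{n \in I_p}
\big(p 1_{n \equiv r_p \Mod{p}} - 1\big) g(P(n)) \Big|
\ll M Q^{1-3\theta},
$$
with an implied constant that depends on $t$ alone.
\end{proposition}

\begin{proof}
Put $\nu_p(n)=p1_{n \equiv r_p \Mod{p}}-1$. The left hand side equals
$\sum_n w(n)g(P(n))$, where $w=\sum_{p \leq Q} c_p 1_{I_p}\nu_p$ for
suitable $|c_p|=1$. By Lemma \ref{lem:pet} it suffices to show that
$U_s(w) \ll Q^{2^s-1}$.

Expand $U_s(w)$ as a sum over tuples of primes
$(p_\omega)_{\omega \in \{0,1\}^s}$. For each tuple we have to sum
$$
H(n,h) = \prod_{\omega \in \{0,1\}^s} \nu_{p_\omega}(n+\omega \cdot h)
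$$
over the convex subset of $[-2M,2M]^{s+1}$ defined by the conditions
$n+\omega \cdot h \in I_{p_\omega}$. The number of tuples, the period of
$H$ and $\|H\|_\infty$ are each at most $Q^{2^s}$. Since
$Q^{3 \cdot 2^s} \leq M$, \eqref{eq:packing} yields
$$
U_s(w) \ll 1 + \sum_{(p_\omega)} |\E H|.
$$
By the Chinese remainder theorem, $\E H$ is a product of one factor for
each distinct prime $p$ in the tuple. Suppose that $p$ occurs $j$ times.
If $j=1$, the factor vanishes. If $j \geq 2$, its modulus is at most
$p^{j-2}(\E|\nu_p|)^2 \leq 4Q^{j-2}$, because any two of the forms
$n+\omega \cdot h$ are independent and uniformly distributed modulo $p$.
A tuple containing exactly $l$ distinct primes therefore has
$\E H \ll Q^{2^s-2l}$. There are $O(Q^l)$ such tuples, and $l \geq 1$.
\end{proof}

\section{Binary quadratic forms and their genera}

In this section we express the genus average of $R_f$ as a divisor sum,
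and show that it is close to $R_f$ in the seminorm $\|\cdot\|_N$. Let $f$
be one of $f_1,\dots,f_t$, let $D$ be its discriminant, and let $\chi_D$
be the Kronecker symbol $(\frac{D}{\cdot})$. Since $R_f$ and $\rho_{f,n}$
depend only on the class of $f$, we take all forms to be reduced. Their
coefficients are then $O(1)$.

\subsection{Representation modulo prime powers}

\begin{lemma}[Local densities]\label{lem:local}
For non-zero $n \in \Z_p$ we have
$\rho_{f,n}(p^m)p^{-m} \ll_p 1+v_p(n)$, uniformly in $m$. The limit
$\sigma_p(n) = \lim_{m \to \infty} \rho_{f,n}(p^m)p^{-m}$ exists and is
unchanged when $n$ is multiplied by the square of a unit. If
$p \nmid 2D$, then
\begin{equation}\label{eq:good}
\sigma_p(n) = \Big(1-\frac{\chi_D(p)}{p}\Big)
\sum_{j=0}^{v_p(n)} \chi_D(p)^j .
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho^*_{f,n}(p^m)$ count only the solutions
$z \not\equiv 0 \Mod{p}$. For $m \geq 2$, writing the other solutions as
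$z=pz'$ gives
$$
\frac{\rho_{f,n}(p^m)}{p^m} = \frac{\rho^*_{f,n}(p^m)}{p^m}
+ 1_{p^2 \mid n} \frac{\rho_{f,n/p^2}(p^{m-2})}{p^{m-2}}.
$$
The linear map $z \mapsto \nabla f(z)$ has determinant $-D$, so
$\nabla f(z)$ has valuation at most $v_p(D)$ when
$z \not\equiv 0 \Mod{p}$. By Hensel's lemma, $\rho^*_{f,n}(p^m)p^{-m}$
takes the same value $\sigma_p^*(n)$ for all $m>2v_p(D)$. In particular,
it is $O_p(1)$ for all $m$ and $n$. Iterating the recursion, we obtain
the stated bound and
$\sigma_p(n)=\sum_{0 \leq 2j \leq v_p(n)} \sigma_p^*(n/p^{2j})$. The
invariance follows on multiplying $z$ by a unit.

If $p \nmid 2D$, then $f$ is equivalent modulo $p$ to $xy$ or to the norm
form of $\mathbb{F}_{p^2}$, according as $\chi_D(p)=1$ or $-1$. Thus
$\sigma_p^*(n)=\rho^*_{f,n}(p)/p$ equals $1-\chi_D(p)/p$ if $p \nmid n$,
and $(1+\chi_D(p))(1-\chi_D(p)/p)$ if $p \mid n$. This implies
\eqref{eq:good}.
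\end{proof}

\subsection{The genus average}
Two positive definite forms lie in the same genus if they are equivalent
over every $\Z_p$. Let $\Rg(n)$ be the mean of $R_{f'}(n)$ as $f'$ runs
over the proper equivalence classes in the genus of $f$. Let $\cO$ be the
quadratic order of discriminant $D$. All ideals below are invertible
ideals of $\cO$; their norm is multiplicative and satisfies
$\fa\bar\fa=\Nm(\fa)\cO$. The following results hold whether or not $D$
is fundamental.

\begin{theorem}\label{thm:classical}
\begin{enumerate}[\upshape(a)]
\item \textup{(Gauss, Dedekind; see \cite[\S3, \S7]{Cox})}
Attach to an ideal $\fa$ the form $\Nm(z)/\Nm(\fa)$, written in an
oriented basis of $\fa$. This induces a bijection from the class group of
$\cO$ to the set of proper classes of primitive positive definite forms
of discriminant $D$. The genera correspond to the cosets of the subgroup
of squares.
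\item \textup{(de la Vall\'ee Poussin \cite{VP})}
For each ideal class and all large $Q$, there are $\gg Q/\log Q$ primes
$p \leq Q$ that are norms of ideals in that class or, equivalently, are
represented by the corresponding form.
\item \textup{(Siegel \cite{Siegel})}
For every $n \geq 1$,
$$\Rg(n) = \frac{\pi}{\sqrt{-D}} \prod_p \sigma_p(n),$$
where the primes are taken in increasing order.
\end{enumerate}
\end{theorem}

Put $q=8|D_1 \cdots D_t|$ and let $\chi$ be the character modulo $q$
induced by $\chi_D$. It is real and non-principal. Define
$$
\kappa = \frac{2\pi}{\sqrt{-D}\,L(1,\chi)}, \qquad
\sigma(n) = \prod_{p \mid q} \sigma_p(n), \qquad
u(n) = \prod_{p \mid q} p^{v_p(n)}.
$$
When the form $f=f_i$ needs to be specified, we write $\chi_i$,
$\kappa_i$, $\sigma_i$ and $\sigma_{i,p}$. For $p \mid q$, every element
of $1+q\Z_p$ is a square. Lemma \ref{lem:local} therefore shows that, for
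$u \mid q^\infty$,
\begin{equation}\label{eq:phi}
\phi_u(m) := \sigma(um) 1_{(m,q)=1}
\quad \text{has period $q$ and is $O(u^\eps)$.}
\end{equation}
We shall often use that $\sum_{u \mid q^\infty} u^{-\eps} \ll 1$.

\begin{lemma}\label{lem:genus}
Let $n \geq 1$ and $m=n/u(n)$. Then $R_f(n) \ll \Rg(n) \ll n^\eps$. If
$m$ is not a square, then
$$
\Rg(n) = \kappa\, \sigma(n) \sum_{a \mid m,\ a \leq \sqrt m} \chi(a).
$$
\end{lemma}

\begin{proof}
Siegel's formula and \eqref{eq:good} give
\begin{equation}\label{eq:siegel}
\Rg(n) = \frac{\kappa}{2}\, \sigma(n) \sum_{a \mid m} \chi(a),
\end{equation}
which implies the bounds. Since $\chi(m/a)=\chi(m)\chi(a)$, the identity
will follow on pairing $a$ with $m/a$, provided that $\chi(m)=1$ whenever
$\sigma(n) \neq 0$. In that case $f$ represents $n$ modulo $u(n)q$, so it
takes a value $u(n)m'$ with $m' \equiv m \Mod{q}$ and $m'>0$. Applying
\eqref{eq:siegel} to this value, we see that
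$\sum_{a \mid m'}\chi(a) \neq 0$. The substitution $a \mapsto m'/a$
multiplies this sum by $\chi(m')$, whence $\chi(m)=\chi(m')=1$.
\end{proof}

\subsection{Comparison of forms in one genus}

\begin{proposition}\label{prop:genus}
We have $\|R_f-\Rg\|_N \ll N^{1-\theta^2/2}$.
\end{proposition}

\begin{proof}
It suffices to compare $R_f$ with $R_{f'}$ for a form $f'$ in the same
genus. Let $\fa$ and $\fa'$ be ideals corresponding to $f$ and $f'$, and
write $[\fa']=C^2[\fa]$ for an ideal class $C$. Put $Q=N^{\theta/2}$. Let
$\mathcal P$ be the set of primes $p \leq Q$ that do not divide
$f(1,0)f'(1,0)$ and are the norm of some $\fp \in C$. Then
$|\mathcal P| \gg Q/\log Q$.

For $p \in \mathcal P$, the ideals $\fp\fa \subset \fa$ and
$\bar\fp\fa' \subset \fa'$ are sublattices of index $p$, and both lie in
the class $C[\fa]$. Thus $\bar\fp\fa'=\mu\fp\fa$ for some
$\mu \in \mathbb{Q}(\sqrt D)$, whose norm must be $\Nm(\fa')/\Nm(\fa)$.
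In coordinates, multiplication by $\mu$ is a bijection between two
sublattices $\Lambda_p,\Lambda_p' \subset \Z^2$ of index $p$ that carries
$f$ to $f'$. For $g \in \cC$ and $0 \leq X \leq N$ we therefore have
\begin{equation}\label{eq:neighbour}
\sum_{z \in \Lambda_p,\ f(z) \leq X} g(f(z))
= \sum_{z \in \Lambda_p',\ f'(z) \leq X} g(f'(z)).
\end{equation}

All values of $f$ on $\Lambda_p$ are divisible by $p$, so
$(1,0) \notin \Lambda_p$. It follows that
$\Lambda_p=\{(x,y): x \equiv r_p y \Mod{p}\}$ for some $r_p$. The ellipse
$f \leq X$ lies in a square $[-M,M]^2$ with $N^{1/2} \leq M \ll N^{1/2}$,
and meets each horizontal line in an interval. We apply Proposition
\ref{prop:residues} to $P(x)=f(x,y)$ for each $y$ and sum over $y$. This
gives
$$
\sum_{p \in \mathcal P} \Big|\,
p \sum_{z \in \Lambda_p,\ f(z) \leq X} g(f(z))
- \sum_{0 \leq n \leq X} R_f(n) g(n) \Big| \ll N Q^{1-3\theta}.
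$$
The same holds for $f'$ and $\Lambda_p'$. Using \eqref{eq:neighbour} and
dividing by $|\mathcal P|$, we find
$$
\sum_{0 \leq n \leq X} (R_f(n)-R_{f'}(n)) g(n) \ll N Q^{-\theta}.
$$
The sum over any subinterval of $[1,N]$ is a difference of two such sums.
\end{proof}

\section{Short divisor sums and the local factors}

We now define the approximants and prove all of Proposition
\ref{prop:approx} except part (b). For $n \in [N]$ and $A>0$ let
$$
T^\chi_{A,N}(n) = \sum_{a \mid n,\ a \leq A\sqrt{n/N}} \chi(a).
$$
Only divisors $a \leq A$ occur here, and the choice $A=\sqrt N$ gives the
cut-off in Lemma \ref{lem:genus}.

\begin{definition}[The approximants]
With $Y=N^{1/(4t)}$, put
$$
R_i^\sharp(n)
= \kappa_i\, \sigma_i(n)\, 1_{u(n) \leq Y}\, T^{\chi_i}_{Y,N}(n).
$$
\end{definition}

These functions are $O(N^\eps)$ on $[N]$. The next lemma will be applied
to two different systems, so in its statement $d$, $t$, $\Psi$ and the
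characters are arbitrary.

\begin{lemma}[Correlations of short divisor sums]\label{lem:short}
Let $\Psi:\Z^d \to \Z^t$ have finite complexity and let
$\chi_1,\dots,\chi_t$ be non-principal characters modulo $q$. Then
$$
\fS = \prod_{i=1}^t L(1,\chi_i) \prod_{p \nmid q}
\int_{\Z_p^d} \prod_{i=1}^t \bigg( \Big(1-\frac{\chi_i(p)}{p}\Big)
\sum_{j=0}^{v_p(\psi_i(x))} \chi_i(p)^j \bigg) dx
$$
converges and is $O(1)$. Let $K \subseteq [-N,N]^d$ be convex with
$\Psi(K) \subseteq [1,N]^t$, and let $H:\Z^d \to \C$ be periodic modulo
some $m \mid q^\infty$. For $A \geq 1$ and $A_1,\dots,A_t \in [A/2,A]$ we
have
\begin{multline*}
\sum_{n \in K \cap \Z^d} H(n)
\prod_{i=1}^t T^{\chi_i}_{A_i,N}(\psi_i(n)) \\
= \big(\fS \vol(K) + O(N^dA^{-1/2})\big)\, \E H
+ O\big(m A^{2t} N^{d-1} \|H\|_\infty\big).
\end{multline*}
\end{lemma}

\begin{proof}
For $a \in \N^t$ let $\alpha(a)$ be the density of those $n \in \Z^d$
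with $a_i \mid \psi_i(n)$ for all $i$, and put
$\xi(a)=\alpha(a)\prod_i \chi_i(a_i)$. We open the divisor sums. At most
$A^t$ tuples $a$ contribute, and their entries are coprime to $q$, hence
to $m$. For fixed $a$, the conditions
$a_i \leq y_i(x) := A_i\sqrt{\psi_i(x)/N}$ intersect $K$ with
half-spaces. By \eqref{eq:packing} and the Chinese remainder theorem, the
sum in question equals
\begin{equation}\label{eq:opened}
\E H \int_K \sum_{a:\ a_i \leq y_i(x)} \xi(a)\, dx
+ O\big(m A^{2t} N^{d-1} \|H\|_\infty\big).
\end{equation}

The function $\xi$ is multiplicative in $t$ variables. Write it as the
Dirichlet convolution of $\prod_i \chi_i(a_i)/a_i$ with a multiplicative
function $\eta$. With the notation $p^j=(p^{j_1},\dots,p^{j_t})$, this
means that
\begin{equation}\label{eq:eta}
\eta(p^j) = \sum_{\omega \in \{0,1\}^t,\ \omega \leq j}
\xi(p^{j-\omega}) \prod_{i=1}^t \Big(-\frac{\chi_i(p)}{p}\Big)^{\omega_i}.
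\end{equation}
For every $p$ and $i$ we have $\alpha(p^j) \ll p^{-j_i}$, and hence
$\eta(p^j) \ll p^{-\max_i j_i}$. If $p$ is large in terms of $\dot\Psi$,
then the components of $\dot\Psi$ are non-zero and pairwise independent
modulo $p$. In that case $\alpha(p^j)=p^{-j_i}$ when all entries of $j$
other than $j_i$ vanish, and $\alpha(p^j) \leq p^{-j_i-j_l}$ for all $j$
and all $i \neq l$. For these primes \eqref{eq:eta} shows that
$\eta(p^j)=0$ if $j$ has exactly one non-zero entry, and that
$\eta(p^j) \ll p^{-1-\max_i j_i}$ if it has more. Therefore
$$
\sum_{b \in \N^t} |\eta(b)| \lcm(b_1,\dots,b_t)^{1/2}
= \prod_p \big(1+O(p^{-3/2})\big) \ll 1.
$$
Since $\sum_{a \leq y}\chi_i(a)/a = L(1,\chi_i)+O(\min(1,y^{-1/2}))$ for
all $y>0$, we deduce
\begin{align*}
\sum_{a:\ a_i \leq y_i} \xi(a)
&= \sum_{b \in \N^t} \eta(b)
\prod_{i=1}^t \sum_{a_i \leq y_i/b_i} \frac{\chi_i(a_i)}{a_i} \\
&= \prod_{i=1}^t L(1,\chi_i) \sum_{b \in \N^t} \eta(b)
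+ O\Big(\sum_{i=1}^t y_i^{-1/2}\Big).
\end{align*}
By \eqref{eq:eta}, the Euler factor of $\sum_b \eta(b)$ at $p$ is
$\prod_i(1-\chi_i(p)/p) \sum_j \xi(p^j)$. This is $1$ if $p \mid q$, and
is the integral in the definition of $\fS$ otherwise. So the main term
above is $\fS$, and $\fS \ll 1$. Finally,
$\int_K (\psi_i(x)/N)^{-1/4}dx \ll N^d$ because $\psi_i$ is not constant.
The integral in \eqref{eq:opened} is thus $\fS\vol(K)+O(N^dA^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}, except part
\textup{(b)}]
The set of $x \in \Z_p^d$ with $p^j \mid \psi_i(x)$ has measure
$O(p^{-j})$. By Lemma \ref{lem:local} and dominated convergence, the
limit $\beta_p$ exists and equals
$$
\beta_p = \int_{\Z_p^d} \prod_{i=1}^t \sigma_{i,p}(\psi_i(x))\, dx
\ll_p 1.
$$
In view of \eqref{eq:good}, we have
$\fS=\prod_i L(1,\chi_i)\prod_{p \nmid q}\beta_p$. In particular,
$\prod_p \beta_p$ converges and is $O(1)$.

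For a tuple $\mathbf u=(u_1,\dots,u_t)$ with $u_i \mid q^\infty$, put
$$
H_{\mathbf u}(n)
= \prod_{i=1}^t \sigma_i(\psi_i(n))\, 1_{u(\psi_i(n))=u_i},
$$
with the value $0$ if some $\psi_i(n)$ vanishes. This function is
non-negative and, by \eqref{eq:phi}, periodic modulo $qu_1 \cdots u_t$.
If we write $\prod_{p \mid q}\beta_p$ as an integral over
$\prod_{p \mid q}\Z_p^d$, then $\E H_{\mathbf u}$ is the contribution of
the set on which $v_p(\psi_i)=v_p(u_i)$ for all $i$ and all $p \mid q$.
Hence $\sum_{\mathbf u} \E H_{\mathbf u}=\prod_{p \mid q}\beta_p$, and
the tuples with $\max_i u_i=u$ contribute $O(u^{-1+\eps})$ to this sum.
It follows that
$$
\sum_{\mathbf u:\ u_i \leq Y} \E H_{\mathbf u}
= \prod_{p \mid q} \beta_p + O(Y^{-1/2}).
$$
We apply Lemma \ref{lem:short}, with all $A_i=A=Y$, to each of the
$O(Y^\eps)$ functions $H_{\mathbf u}$ in this sum. Recalling the
definition of $\kappa_i$, we obtain
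$$
\sum_{n \in K \cap \Z^d} \prod_{i=1}^t R_i^\sharp(\psi_i(n))
= \beta_\infty \prod_p \beta_p
+ O\big(N^dY^{-1/2} + N^{d-1}Y^{3t+\eps}\big).
$$
This proves (a) for any $c \leq 1/(8t)$.
\end{proof}

\section{Removal of the large divisors}

This section makes \eqref{eq:idea} precise. The character $\chi$ is one
of $\chi_1,\dots,\chi_t$, and we abbreviate $T^\chi_{A,N}$ to $T_{A,N}$.

\begin{proposition}\label{prop:large}
For $1 \leq Z \leq \sqrt N$ we have
$$\|T_{\sqrt N,N}-T_{Z,N}\|_N \ll N Z^{-\theta^3}.$$
\end{proposition}

\begin{proof}
Fix $g \in \cC$, an interval $I \subseteq [1,N]$ and
$\lambda \in [1/2,1]$, and put
$$
S_A = \sum_{n \in I} \big(T_{A,N}(n)-T_{\lambda A,N}(n)\big) g(n).
$$
By dyadic decomposition it suffices to show, uniformly in $g$, $I$ and
$\lambda$, that
\begin{equation}\label{eq:goal}
S_A \ll N A^{-\theta^3} \qquad (1 \leq A \leq \sqrt N).
\end{equation}

\emph{Small divisors.} Suppose that $A \leq N^\theta$. Let
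$w=1_I(T_{A,N}-T_{\lambda A,N})$, and form $U_s(w)$ with $M=N$. This is
$N^{-s-1}$ times a correlation along the finite complexity system
$(n+\omega \cdot h)_{\omega \in \{0,1\}^s}$, taken over the convex set on
which all these forms lie in $I$. Multiply out the differences and apply
Lemma \ref{lem:short} with $H=1$ to each resulting sum. The main terms
are all equal, and they cancel because half of them carry a minus sign.
Hence
$$
U_s(w) \ll A^{-1/2} + A^{2^{s+1}}N^{-1}
\leq A^{-1/2} + N^{-1/3} \ll A^{-1/2},
$$
and Lemma \ref{lem:pet} gives
\begin{equation}\label{eq:small}
S_A \ll N A^{-\theta} \qquad (1 \leq A \leq N^\theta).
\end{equation}

\emph{Moving a prime.} For any $A$ we may write
$S_A=\sum_{(a,b) \in \Omega_A}\chi(a)g(ab)$, where
$$
\Omega_A = \Big\{ (a,b) \in \N^2 :\ ab \in I,\quad
\frac{\lambda^2A^2}{N} < \frac ab \leq \frac{A^2}{N} \Big\}.
$$
On this set $a \leq A$ and $b \leq 2N/A$. When either variable is fixed,
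the other runs through an interval.

Suppose now that $N^\theta < A \leq \sqrt N$. Put $Q=N^{\theta^2}$, so
that $Q \leq A^\theta$, and let $p$ run over the primes in $(Q/2,Q]$. The
conditions $(pa,b) \in \Omega_A$ and $(a,pb) \in \Omega_{A/p}$ are
equivalent. Let $V_p$ be the sum of $\chi(a)g(pab)$ over the pairs
$(a,b) \in \N^2$ that satisfy them. The first description of $V_p$ gives
$$
\sum_p |\chi(p)pV_p - S_A|
\leq \sum_{b \leq 2N/A} \sum_p
\Big| \sum_{a:\,(a,b) \in \Omega_A} (p1_{p \mid a}-1)\chi(a)g(ab) \Big|
\ll N Q^{1-3\theta}.
$$
Here we applied Proposition \ref{prop:residues} with $M=A$, using that
$a \mapsto \chi(a)g(ab)$ is a linear combination of $q$ members of $\cC$
with bounded coefficients. The second description gives
$$
\sum_p |pV_p - S_{A/p}|
\leq \sum_{a \leq 2A/Q} \sum_p
\Big| \sum_{b:\,(a,b) \in \Omega_{A/p}} (p1_{p \mid b}-1)g(ab) \Big|
\ll N Q^{1-3\theta},
$$
by the same proposition, now with $M=2NQ/A \geq A$ and with intervals
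that depend on $p$. There are $\gg Q/\log Q$ primes in $(Q/2,Q]$, so at
least one of them satisfies
$$
S_A = \chi(p) S_{A/p} + O(NQ^{-\theta}).
$$

We repeat this step for as long as the parameter exceeds $N^\theta$.
After $O(\theta^{-2})$ steps we reach some $A'$ with
$N^{\theta/2} \leq A' \leq N^\theta$. By \eqref{eq:small},
$$
|S_A| \leq |S_{A'}| + O(N^{1-\theta^3})
\ll N^{1-\theta^2/2} + N^{1-\theta^3} \ll N^{1-\theta^3}.
$$
Together with \eqref{eq:small}, this establishes \eqref{eq:goal}.
\end{proof}

\section{Completion of the approximation}

It remains to prove Proposition \ref{prop:approx}(b). Let $f=f_i$ and
$R^\sharp=R_i^\sharp$. By Proposition \ref{prop:genus} we may replace
$R_f$ by $\Rg$, at a cost of $O(N^{1-\theta^2/2})$.

Write $n \in [N]$ as $um$ with $u=u(n)$. Since $\chi$ is supported on
integers coprime to $q$, we have $T_{Y,N}(n)=T_{Y,N/u}(m)$. If $u \leq Y$
and $m$ is not a square, Lemma \ref{lem:genus} therefore gives
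$$
\Rg(n)-R^\sharp(n)
= \kappa\, 1_{u \leq Y}\, \phi_u(m)
\big( T_{\sqrt{N/u},\,N/u}(m) - T_{Y,\,N/u}(m) \big).
$$
The number of remaining $n \in [N]$ is at most
$$
\sum_{u \mid q^\infty,\ u>Y} \frac Nu
+ \sum_{u \mid q^\infty} \Big(\frac Nu\Big)^{1/2} \ll NY^{-1/2},
$$
and at these integers both sides of the identity are $O(N^\eps)$. We now
sum against $g \in \cC$ over an interval, separately for each $u$. As
$m \mapsto g(um)$ lies in $\cC$, we obtain
$$
\|\Rg-R^\sharp\|_N \ll N^{1+\eps}Y^{-1/2}
+ \sum_{u \mid q^\infty,\ u \leq Y}
\big\| \phi_u \big(T_{\sqrt{N/u},\,N/u}-T_{Y,\,N/u}\big) \big\|_{N/u}.
$$
For $u \leq Y$ we have $Y \leq \sqrt{N/u}$. By \eqref{eq:twist},
\eqref{eq:phi} and Proposition \ref{prop:large}, the term indexed by $u$
is $O(u^{-1+\eps}NY^{-\theta^3})$. The sum over $u$ converges, and
altogether
$$
\|R_f-R^\sharp\|_N \ll NY^{-\theta^3} = N^{1-\theta^3/(4t)}.
$$
Thus Proposition \ref{prop:approx} holds with $c=\theta^3/(4t)$, and
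Theorem \ref{thm:main} holds with $\delta=\theta^3/(12t)$. \qed

\end{document}
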